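# The Λ(p) selection problem in non-commutative $L_p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Bourgain, any $N$ uniformly bounded orthogonal functions contain $N^{2/p}$ functions which satisfy Khintchine's inequality in $L_p$, $2<p<\infty$. We show that for coefficients in arbitrary non-commutative $L_p$-spaces the correct exponent is $1/\lceil p/2\rceil$. Thus the theorem fails whenever $p$ is not an even integer. For $p$ close to 2 it fails already for random sets of integers. Kashin's theorem on random subspaces of $\ell_1^N$ fails too, once the dimension exceeds $N^{1/2+\varepsilon}$. The coefficients generate a von Neumann algebra whose trace is a sum over planar pictures. The case of matrix coefficients is left open.

## §0. Introduction

Pisier's inequality for $p$-orthogonal sums [P1], like Harcharras's construction of large non-commutative Λ(p)-sets [H], is confined to even integers $p$. The scalar theory had the same limitation from Rudin's paper [R] until Bourgain [B] removed it. He proved that for $2<p<\infty$ any $N$ orthogonal functions bounded by 1 contain $N^{2/p}$ functions satisfying Khintchine's inequality in $L_p$, with a constant depending only on $p$. A random choice works with high probability (see also [T1, BIK]). Our aim is to find what becomes of this theorem when the coefficients are operators. It turns out that the restriction to even integers cannot be removed.

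Let $(M,\tau)$ denote a von Neumann algebra with a faithful normal tracial state. For a finite family $a=(a_i)$ in $L_p(\tau)$ we put, following [P1],
$$S(a,p)=\max\Big\{\big\|(\textstyle\sum a_i^*a_i)^{1/2}\big\|_p,\ \big\|(\sum a_ia_i^*)^{1/2}\big\|_p\Big\}.$$
Given functions $(\varphi_i)_{i\in\Lambda}$ on a probability space, let $K_p(\Lambda)$ be the least constant such that, for all $(M,\tau)$ and all $a$,
$$\Big\|\sum_{i\in\Lambda}\varphi_i\otimes a_i\Big\|_p\le K_p(\Lambda)\,S(a,p).\tag{0.1}$$
For independent signs this is Lust-Piquard's inequality [LP]. Our main result is the following.

**Theorem 0.1.** *Let $2<p<\infty$, $k=\lceil p/2\rceil$ and $\varepsilon>0$. There are $C,c>0$ with the following properties.*

*(i) Any $N$ orthogonal functions bounded by 1 contain a subsystem $\Lambda$ with $|\Lambda|\ge N^{1/k-\varepsilon}$ and $K_p(\Lambda)\le C$.*

*(ii) For all large $N$ there are $N$ orthonormal $\pm1$-valued functions such that **every** subsystem $\Lambda$ with $|\Lambda|\ge N^{1/k+\varepsilon}$ has $K_p(\Lambda)\ge N^c$.*

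For instance, the exponent is $1/2$ throughout $2<p\le4$. Part (i) is a short variation on [H] and [P1, §4], and the substance lies in (ii). The same obstruction affects Bourgain's random sets of integers when $p<9/4$.

**Theorem 0.2.** *Let $8/9<\alpha<1$ and $p>2$. Let $\Lambda$ be a uniformly random subset of $\{1,\dots,N\}$ with $\lceil N^\alpha\rceil$ elements, viewed as a set of characters of the circle. With probability tending to 1 we have $K_p(\Lambda)\ge N^c$, where $c=c(\alpha,p)>0$.*

For $1\le q<2$, Khintchine's inequality is a lower bound in terms of
$$|||a|||_q=\inf_{a_i=b_i+c_i}\big\|(\textstyle\sum b_i^*b_i)^{1/2}\big\|_q+\big\|(\sum c_ic_i^*)^{1/2}\big\|_q .$$
In the scalar case it holds for $n$ random sign functions on $Cn$ points [K, S]. Pisier [P2] obtained the non-commutative inequality on about $n^2$ points. He asked whether fewer suffice, and raised the possibility of an operator space version of Kashin's theorem.

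**Theorem 0.3.** *Let $1\le q<2$, $\varepsilon>0$ and $N\le n^{2-\varepsilon}$. Let $\varphi_1,\dots,\varphi_n$ be independent random sign functions on $N$ points of equal mass. With probability tending to 1 there are $(M,\tau)$ and $a\ne0$ with*
$$\Big\|\sum\varphi_i\otimes a_i\Big\|_q\le n^{-c}\,|||a|||_q,\qquad c=c(q,\varepsilon)>0 .$$

The three counterexamples come from one construction, Theorem 3.1. We prescribe the joint moments of the $a_i$ as sums over planar pictures, and the main work is to prove that this functional is positive.

The method owes much to sum-of-squares lower bounds in complexity theory. The recursive factorization along minimal cuts comes from [BH], and the bounds by vertex separators from [AMP]. For random point clouds see [GJ, DKPP], the second of which has the same threshold $N=n^k$. Those papers produce functionals on commutative polynomials that are positive only up to a limited degree. Here planarity gives positivity in *all* degrees, with exponentially bounded moments, and hence bounded operators. Traces given by planar maps are familiar from matrix models [GM]. Lemma 4.4 was suggested by [BV] and resembles an argument in [JSW].

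**Remark 0.4.** We allow all $(M,\tau)$, as in the inequalities of [P1, §4] and [P2, §1]. Complete boundedness, and with it the question in [P2], involves matrix coefficients only. We do not know whether our algebras embed in ultraproducts of matrix algebras. If they do, all our counterexamples hold with matrices. So a matrix version of Bourgain's theorem, for a single non-even $p$, would make some of them counterexamples to Connes' embedding problem, whose negative solution [J] is a deep result. Nor do we exclude large sets of integers with special structure.

## §1. Pictures and Cuts

In §§1–4 we fix an integer $k\ge2$ and a number $\theta$ with $k-1<\theta<k$, and we assume $N\le n^\theta$ with $n$ large. Constants $C$ depend neither on $n$ nor on the pictures.

A *picture* is drawn in a rectangle and is considered up to isotopy. It consists of finitely many disjoint closed discs, the *cells*, and disjoint arcs, the *lines*. A cell may meet the top side in one interval and the bottom side in one interval. These intervals are its *gates*. Each end of a line lies outside the gates, and is either a *terminal* (a point of the top or bottom) or a *node* (a boundary point of a cell). Otherwise cells and lines avoid each other and the sides.

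The *edges* are the lines, of length 1, and the arcs into which nodes and gates divide the boundaries of the cells, of length $\theta/2$. We require every edge to be connected through edges to the top or the bottom. Since the number of rooted planar maps grows exponentially [Tu], there are at most $C^{v+m}$ pictures with $v$ nodes and $m$ terminals and gates.

Cells and lines are called *variables*. Their weights $w$ are $\theta$ and $1$ respectively. A cell and a line are *neighbours* if they share a node. We write $v$ for the number of nodes, and $d(\rho)$, $t(\rho)$ for the numbers of nodes and gates of a cell $\rho$. Let $\ell^+$ be the number of top terminals plus $\theta$ times the number of top gates. Define $\ell^-$ likewise at the bottom.

A *labelling* gives each cell a label $x\in\{1,\dots,N\}$ and each line a label $i\in\{1,\dots,n\}$. We submit it to two kinds of *tests*, each of which is a walk from a node to a node.

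- A *line test* is a line with two nodes. It is passed if the cells at its ends have different labels.
- A *cell test* is a clockwise walk along the boundary of a cell, of between 1 and $2k-1$ edges, not meeting a gate. It is passed if the lines at its ends have different labels.

A *closed* test, one whose ends coincide, always fails. Hence no labelling passes all tests if some cell has $t=0$ and $d<2k$. A cell is *simple* if any two of its nodes are the ends of a test. A cell which is not simple has $d\ge2k(2-t)$.

For a set $U$ of nodes, let $\partial U$ be the set of edges having exactly one end in $U\cup\text{top}$. Let $|\partial U|$ be its total length, and let $h(U)$ be the total weight of the variables having an edge in $\partial U$. We call $U$ *clean* if each of its nodes is joined to the top within $U$, and each other node is joined to the bottom outside $U$.

**Lemma 1.1.** *(i) $|\partial(U\cup U')|+|\partial(U\cap U')|\le|\partial U|+|\partial U'|$.*

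*(ii) If $U$ is clean, there is a simple curve from left to right, unique up to isotopy, which crosses exactly the edges of $\partial U$, once each. It divides the picture into two pictures, and $|\partial U|=h(U)$.*

*(iii) For any $U$ there is a set $\tilde U$ with $|\partial\tilde U|\le h(U)$ which contains no node joined to the bottom outside $U$.*

**Proof.** Part (i) holds edge by edge. For (ii), contract the top and the bottom to points and regard the other two sides as edges. We obtain a connected plane graph in which each cell is a face. Together with the two new edges, $\partial U$ is a cut with connected shores, hence a simple cycle of the dual graph. This cycle gives the curve, and it visits each cell at most once.

For (iii), first remove from $U$ the nodes not joined to the top within $U$. Then add the nodes not joined to the bottom in the complement. The result is clean and $\partial\tilde U\subset\partial U$. ∎

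## §2. Norm Estimates

We use a real $N\times n$ random matrix $(\xi_{xi})$ of one of two kinds, with a parameter $\omega\in[\theta,k)$.

**(R)** The $\xi_{xi}$ are independent signs, and $\omega=\theta$.

**(T)** Here $k=2$, $\theta<9/8$ and $\omega=2\theta-\frac14$. We take $\xi_{xi}=\sqrt2\cos(2\pi\gamma_ix/N+\phi_i)$, where $\gamma_i\in\{1,\dots,N\}$ and $\phi_i\in[0,2\pi]$ are independent and uniform.

Put $e(\rho)=\omega-\theta$ if $\rho$ is simple, and $e(\rho)=\theta$ otherwise. With $c_0=\min\{1-\omega/k,\ 1/(5k+1)\}$, every cell satisfies
$$d-(2-t)(\theta+e)\ge c_0d\qquad\text{provided that } d\ge k(2-t).\tag{2.1}$$
The *product* of a labelling is $\prod_{\rm nodes}n^{-1/2}\xi_{xi}$, where $x$ and $i$ are the labels meeting at the node.

A *system* is a picture with two further data. First, we are given sets $R_1,R_2$ of variables, containing those which meet the top and the bottom respectively. Variables without nodes belong to both. Secondly, some pairs of distinct nodes are *tied*. Two tied nodes lie on one cell, fewer than $2k$ steps apart in the cyclic order of its nodes. Their lines are also called tied.

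The matrix $A$ of the system has its rows indexed by the labellings of $R_1$ and its columns by those of $R_2$. An entry is the sum of the products of all labellings which extend both, pass all tests, and give equal labels to lines tied together.

A *star* is a component consisting of a cell outside $R_1\cup R_2$ and of lines with one node, all in $R_1\cap R_2$. It contributes a diagonal tensor factor to $A$. This factor vanishes unless $d\ge2k$, and then its norm is at most
$$N(2/n)^{d/2}\le n^{-c_0d/4}.\tag{2.2}$$

Sets of variables $Z_1\subset Y_1$ form a *barrier for $R_1$* if

- $Y_1$ contains all of $R_1$, except possibly lines with two nodes;
- each $u\in Y_1\setminus Z_1$ lies outside $R_2$, is not a tied line, and has all its neighbours in $Y_1$.

Barriers $Z_2\subset Y_2$ for $R_2$ are defined symmetrically. Given one of each, put $e=0$ on lines and set
$$\Phi=\sum_u\Phi(u)-2v,\qquad \Phi(u)=w(u)\big(2-1_{Z_1}(u)-1_{Z_2}(u)\big)+e(u)\big(2-1_{Y_1}(u)-1_{Y_2}(u)\big).$$

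**Proposition 2.1.** *Let $\eta>0$. With probability tending to 1, every system without stars admits barriers such that $\|A\|\le n^{\eta v+\Phi/4}$.*

**Proof.** *Step 1: reduction to bounded size.* Join two nodes if they lie on one line or are cyclically consecutive on one cell. This graph is planar, of degree at most 3. By the Lipton–Tarjan theorem [LT], for any $B$ we can delete a set $X$ of at most $Cv/\sqrt B$ nodes so that the remaining components have at most $B$ nodes.

*Pin* every line having a node within distance $2k$ of $X$, and every neighbour of such a line. At most $C|X|$ variables are pinned. An unpinned variable has all its nodes in one component. A test or tie comparing an unpinned variable has both ends in one component.

Each component defines a *small system*. It consists of the nodes of the component, the variables through them, and the tests and ties with both ends there, the pinned variables being added to $R_1$ and $R_2$. The definitions above make sense for it. It has no star, because an unpinned cell has only unpinned lines. Once the pinned labels are fixed, $A$ becomes a scalar of modulus at most 1 times a tensor product of identities and submatrices of the matrices of small systems.

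Suppose each small system has barriers with $\|A\|\le n^{\eta/2+\Phi/4}$. Take their unions, and add the pinned variables and those without nodes to all four sets. We obtain barriers for the whole system, whose $\Phi$ is at least the sum of the small ones minus $C|X|$. Summing over the pinned labels costs $n^{C|X|}$. For large $B$ the result follows.

There are finitely many small systems. By Markov's inequality it is enough to show, for each of them and each integer $r$, that
$$\mathbb E\,{\rm Tr}(AA^*)^r\le C_r\,n^{C+r\Phi_{\max}/2},\tag{2.3}$$
where $\Phi_{\max}$ is the maximum over all barriers and $C$ is independent of $r$.

*Step 2: the case* (R). The trace is a sum over labellings of $2r$ copies of the system, arranged in a cycle and sharing alternately $R_2$ and $R_1$. A term has non-zero expectation only if each pair $(x,i)$ occurs at an even number of nodes. Fix the pattern of coincidences among the labels of such a term.

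Open the cycle between two copies, and regard the variables shared there as occurring both before and after all copies. Each copy now has two sides, side $j$ being the one with which it shares $R_j$. In a given copy, let $B_j\supset R_j$ be the set of variables whose label occurs on side $j$. Let $\mu(u)$ be the number of variables of this copy with the same label as $u$. (Cells and lines have separate sets of labels.) Define the *charge*
$${\rm ch}(u)=2w(u)\big(2-1_{B_1}(u)-1_{B_2}(u)\big)/\mu(u).$$
Count each label in its first and in its last copy. This shows that the total weight of the distinct labels is at most $C$ plus a quarter of the sum of all charges. Each term carries the factor $n^{-rv}$. So (2.3) follows if each copy has barriers with ${\rm ch}(u)\le\Phi(u)$ for all $u$.

Let $u$ be a line or a simple cell, with $\mu(u)=1$. Because of the tests, the pair $(x,i)$ at a node of $u$ occurs only once in this copy. It must therefore recur on side 1 or 2. Hence $u$ and its neighbour at that node both lie in $B_1$, or both lie in $B_2$.

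Take $Y_j=B_j$. Let $Z_j$ consist of those $u\in B_j$ which lie in $B_1\cap B_2$, or have $\mu(u)>1$, or are non-simple cells. By the last paragraph these are barriers, and lines and simple cells outside $B_1\cup B_2$ have $\mu\ge2$. The inequality ${\rm ch}(u)\le\Phi(u)$ now follows in every case.

*Step 3: the case* (T). Expand the cosines into exponentials by choosing a sign at each node. Fix these signs and the pattern of coincidences among the labels of lines. The expectation vanishes unless, for each label $i$, we have $\sum\pm x\equiv0 \pmod N$, the sum being over the nodes carrying $i$. Let $W$ be the rational vector space generated by the cells of all copies subject to these relations. The congruences have at most $C_rN^{\dim W}$ solutions.

For lines, define $B_j$, $\mu$ and ch as before. A line outside $B_1\cup B_2$ again has $\mu\ge2$, since $\mathbb E\,\xi_{xi}\xi_{yi}=0$ for $x\ne y$. Given a copy, let $W_j$ be the span of the cells on side $j$, and put a cell in $B_j$ if it lies in $W_j$. Let $D_j$ be the dimension, modulo $W_j$, of the span of the cells of this copy. Then $2\dim W\le C+\sum_{\rm copies}(D_1+D_2)$, so we need barriers with
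$$\sum_{\rm lines}{\rm ch}(u)+2\theta(D_1+D_2)\le\sum_u\Phi(u).\tag{2.4}$$
Observe that a line $u\notin B_2$ gives a relation modulo $W_1$ among at most $2\mu(u)$ cells of this copy, and symmetrically.

Let the cells of $Y_1$ be those of $B_1$. Such a cell is left out of $Z_1$ exactly when it is not in $B_2$ and all its lines are in $B_1$. Let the lines of $Y_1$ be the neighbours of the cells left out, together with the lines of $R_1$ having one node. Such a line is put in $Z_1$ if it lies in $B_2$ or has $\mu>1$. The observation shows that this is a barrier. Define $Y_2,Z_2$ symmetrically.

Each line has a surplus $\Phi(u)-{\rm ch}(u)\ge0$, which is at least $1-2/\mu(u)$ if $u\notin B_1\cap B_2$. Provisionally charge each cell $2\theta(2-1_{B_1}-1_{B_2})$. This exceeds $\Phi(\rho)$ by at most $4\theta-2\omega=\frac12$. It exceeds it only if $\rho$ is simple and lies in $Z_1\setminus B_2$, in $Z_2\setminus B_1$, or outside $B_1\cup B_2$. For each such cell we recover $\frac12$, as follows.

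Suppose that $\rho\notin B_1$ has a line $u\notin B_2$, or symmetrically. Since $\rho$ is simple, it occurs with coefficient $\pm1$ in the relation of $u$. In a random ordering of the cells, $\rho$ comes last in this relation with probability at least $1/(2\mu(u))$. All cells which come last in their relations can be omitted from a spanning set. Thus we may lower the charge of $\rho$ by $\theta/\mu(u)$. Together with half the surplus of $u$ this gives at least $\frac12$.

Otherwise $\rho\notin B_1\cup B_2$ and all its lines lie in $B_1\cap B_2$. Since there is no star, one of them is not in $Y_1\cap Y_2$. Its surplus is at least 1, and we take half of it. Each line has at most two neighbours, so (2.4) follows. ∎

**Corollary 2.2.** *Assume the conclusion of Proposition 2.1. Let $R_1=R_2=R$ consist of the variables meeting the top or bottom and of some further cells. Let $b$ be the number of lines joining a terminal to a cell of $R$. Then the entries of $A$ have modulus at most $n^{\eta v-c_0(v-b)/4-b/2}$.*

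**Proof.** By (2.2) we may discard stars, and we may assume $A\ne0$. We have $R\subset Z_1\cap Z_2$. The lines outside $R$ have two nodes each, so they contribute at most $v-b$ to $\Phi$. By (2.1), the cells outside $R$ contribute at most $(1-c_0)(v-b)$. Hence $\Phi\le-c_0(v-b)-2b$. ∎

## §3. The Trace

**Theorem 3.1.** *(i) Consider* (R) *or* (T)*, and let $p>2k-2$. There is $c>0$ such that, with probability tending to 1, one can find $(M,\tau)$ and self-adjoint $a_1,\dots,a_n\in M$, with $\|a_i\|_\infty\le C$ and $\|a_i\|_2\ge\frac12$, for which*
$$f_x=n^{-1/2}\sum_i\xi_{xi}a_i\quad\text{satisfies}\quad\|f_x\|_p\ge n^c\quad\text{for all }x\le N.$$

*(ii) Consider* (R) *with $k=2$, and let $1\le q<2$. The same holds with the conclusion $\|f_x\|_q\le n^{-c}$.*

**Proof.** Define $\lambda$ by $\lambda^{100k}=n^{c_0/4}$. In case (i) we may assume $p<2k$, and we put $\sigma=(p-2k+2)/2$ and $\kappa=\lambda^{-\sigma}$. In case (ii) we put $\sigma=1$ and $\kappa=1-\lambda^{-2}$. In both cases let
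$$\delta=\kappa\lambda^{2-2k},\qquad n^\eta=\lambda^{\sigma/(10k)}.$$
Fix a matrix $\xi$ which satisfies Proposition 2.1 and has $n^{-1}\sum_i\xi_{xi}^2=1+O(n^{-1/3})$ for all $x$. By Hoeffding's inequality the second condition also holds with high probability.

Give each cell a sign $s_\rho=\pm1$ in addition to its label, and multiply the product of the labelling by
$$\prod_\rho(\delta/2)^{1-t(\rho)/2}(\lambda s_\rho)^{d(\rho)}.\tag{3.1}$$
These weights are multiplicative when pictures are stacked. Summing over all signs and all labellings which pass the tests, we obtain a matrix $V(\Gamma)$ for each picture $\Gamma$. Its rows and columns are indexed by the labels and signs on the top and on the bottom. By Corollary 2.2,
$$\text{the entries of }V(\Gamma)\text{ have modulus at most }\lambda^{-100v}.\tag{3.2}$$

On the free $*$-algebra with self-adjoint generators $a_1,\dots,a_n$, we define
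$$\tau(a_{i_1}\cdots a_{i_m})=\sum_\Gamma V(\Gamma)_{i_1\dots i_m}.$$
Here $\Gamma$ runs over the pictures with no gates and $m$ terminals, all at the bottom. By (3.2) the series converges absolutely and is bounded by $2C^m$. Also $\tau(1)=1$ and $\tau(a_i^2)=1+o(1)$. Moving terminals around the rectangle shows that $\tau$ is tracial. The essential point, proved in §4, is the following.

**Sublemma 3.2.** *For every polynomial $F$ we have $\tau(F^*F)\ge0$.*

Assume this. The sequence $m\mapsto\tau(F^*a_i^{2m}F)$ is log-convex and $O(C^{2m})$, so $\tau(F^*a_i^2F)\le C^2\tau(F^*F)$. The GNS construction therefore yields $(M,\tau)$ with $\|a_i\|_\infty\le C$.

We now compute $\tau(f_x^m)$ for $m\le2k+2$. Each terminal acquires a factor $n^{-1/2}\xi_{xi}$. Split the labellings of $\Gamma$ according to the set $J$ of cells which have label $x$ and are joined by a line to a terminal. Replace each terminal whose line ends on a cell outside $J$ by a new cell with one node and one gate, labelled $x$. This reproduces the factor, and the new line test says exactly that the old cell is not labelled $x$.

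Apply Corollary 2.2 to the new picture, with $J$ as the further cells. Summing over the $b$ lines from $J$ to terminals costs $(2n)^{b/2}$, and a line with two terminals costs at most 2. If the new picture has $v>b$ nodes, then $v-b\ge v/(4k)$, since $b\le 2k+2$. Its contribution is then at most $C\lambda^{-23v}$, and all such terms add up to $O(\lambda^{-23})$.

If $v=b$, the picture is a non-crossing partition of the terminals into lines and cells labelled $x$. Up to factors $1+O(n^{-1/3})$, a line contributes 1 and a cell contributes $\delta\lambda^d$, provided $d$ is even and $d\ge2k$. Other cells give zero. Hence
$$\tau(f_x^2)=1+O(\lambda^{-2}),\qquad\tau(f_x^{2k})=\kappa\lambda^2+O(1),\qquad\tau(f_x^{2k+2})=\kappa\lambda^4+O(\lambda^2).$$

In case (i) the last two moments are asymptotic to $\delta\lambda^{2k}$ and $\delta\lambda^{2k+2}$. Since $p<2k<2k+2$, Hölder's inequality gives $\tau(|f_x|^p)\ge c\,\delta\lambda^p=c\lambda^\sigma$.

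In case (ii) we obtain
$$\tau\big(f_x^2(1-f_x^2/\lambda^2)^2\big)=1-\kappa+O(\lambda^{-2})=O(\lambda^{-2}).$$
So the part of $f_x$ where $|f_x|\le\lambda/2$ has $L_2$-norm $O(1/\lambda)$. The remaining part has $q$-th moment at most $(2/\lambda)^{2-q}\tau(f_x^2)$. Thus $\|f_x\|_q=O(\lambda^{1-2/q})$. ∎

## §4. Positivity

To prove Sublemma 3.2 we cut each picture along its highest and lowest minimal cuts. The tests which straddle a cut prevent an exact factorization. We remove them by inclusion and exclusion, and move the cuts outwards past the tests that fail.

Let $\Gamma$ be a picture. By Lemma 1.1(i) there is a smallest set $U_0$ minimizing $|\partial U|$. Define $U_0'$ in the same way, with top and bottom exchanged. The complement of $U_0'$ minimizes $|\partial U|$, so $U_0\cap U_0'=\emptyset$. A test *crosses* a set if it has nodes both inside and outside it. Let $\mathcal T_0$ be the set of tests crossing $U_0$ or $U_0'$.

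For $j\ge1$, choose any $P_j\subset\mathcal T_{j-1}$. Let $U_j$ be the smallest minimizer of $|\partial U|$ among the subsets of $U_{j-1}$ containing no node of a test in $P_j$. Define $U_j'$ symmetrically. Let $\mathcal T_j$ consist of the tests which cross $U_j$ or $U_j'$ and lie in no earlier $\mathcal T$.

If $P_j$ is empty, the process is stationary from then on. Otherwise one of the two sets shrinks. So it ends, with sets $U_\infty,U'_\infty$. The sequence $(P_j)$ is determined by its union $P$, which we call a *history*.

Every $U_j$ is clean. Indeed, nodes not joined to the top within $U_j$ could be removed without increasing $|\partial U_j|$. By induction, the nodes forbidden to $U_j$ are joined to the bottom through forbidden nodes. So a component of the complement not joined to the bottom could be added to $U_j$, and this would decrease $|\partial U_j|$.

A labelling *obeys* $P$ if it fails every test in $P$ and passes every test outside $\bigcup\mathcal T_j$. Expanding $\prod(1-1_{\rm fail})$ over $\mathcal T_0$, then over $\mathcal T_1$, and so on, we find
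$$1_{\text{passes all tests}}=\sum_P(-1)^{|P|}\,1_{\text{obeys }P}.\tag{4.1}$$
Define $V(\Gamma,P)$ like $V(\Gamma)$, using the labellings which obey $P$.

A picture is *tight* if it has no top gate, no edge with both ends at the bottom, and $|\partial U|>\ell^-$ for every proper subset $U$ of its nodes. A *core* is a picture $\Sigma$ having no edge with both ends on the same side, together with a history $P$ for which $U_\infty=U'_\infty=\emptyset$.

**Lemma 4.1.** *Stacking a tight picture $L$, a core $(\Sigma,P)$ and a reflected tight picture $L'$, with matching boundaries, gives a bijection onto the pairs $(\Gamma,P)$, where $\Gamma$ has no gates and $P$ is a history of $\Gamma$. The matrix $V(\Gamma,P)$ is the product of the three matrices.*

**Proof.** Suppose that $\Gamma$ has a tight upper part $L$ and a reflected tight lower part $L'$, which we identify with their sets of nodes. Let $\Sigma$ be the part between them. If $U\not\supset L$, then $|\partial(U\cap L)|>|\partial L|$, whence $|\partial(U\cup L)|<|\partial U|$ by Lemma 1.1(i). Therefore, as long as the chosen tests lie in $\Sigma$, we have $U_j\supset L$ and $U_j'\supset L'$, and the process in $\Gamma$ agrees with the process in $\Sigma$. So the histories of $\Gamma$ ending with $(L,L')$ are exactly those which make $\Sigma$ a core.

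Given $(\Gamma,P)$, Lemma 1.1(ii) cuts $\Gamma$ uniquely along $U_\infty$ and $U'_\infty$. The outer parts are tight by minimality. Conversely, any stack as in the statement is a picture: each cell of a tight picture has at most one gate, and each of its edges is connected to its top. This gives the bijection. The tests joining different parts lie in $\bigcup\mathcal T_j\setminus P$ and impose no condition, which gives the product formula. ∎

Let $H=\mathbb C^n\oplus\mathbb C^{\{1,\dots,N\}\times\{\pm1\}}$, and let $\mathcal F=\bigoplus_{l\ge0}H^{\otimes l}$ be the algebraic direct sum. The labels and signs on one side of a picture form a basis vector of $\mathcal F$. For monomials $y,y'$, we can compute $\tau(y^*y')$ with the terminals of $y$ on top and those of $y'$ at the bottom. Then (4.1) and Lemma 4.1 give
$$\big(\tau(y^*y')\big)_{y,y'}=\mathbf L\,Q\,\mathbf L^*,\qquad\mathbf L=\sum_{L\ \rm tight}V(L),\qquad Q=\sum_{\rm cores}(-1)^{|P|}V(\Sigma,P).\tag{4.2}$$
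Each row of $\mathbf L$ has finite support, since $\ell^-\le\ell^+$ for tight pictures. Absolute convergence follows from (3.2) and Lemma 4.2 below. It remains to prove $Q\ge0$.

The process above runs independently in the connected components of a picture, viewed as a union of cells and lines. If a component meets only the top, all its nodes stay in every $U_j$, and similarly for the bottom. Thus each component of a core meets both sides, and the components stand side by side. For block matrices on $\mathcal F$, write
$$(X\cdot Y)_{l,l'}=\sum_{j,j'}X_{j,j'}\otimes Y_{l-j,l'-j'},$$
and let $I_l$ be the identity of $H^{\otimes l}$. If $\mathcal C$ denotes the part of $Q$ coming from connected non-empty cores, then
$$Q=I_0+Q\cdot\mathcal C.\tag{4.3}$$
Reflection shows that $\mathcal C$ and $Q$ are hermitian.

There are two connected cores without nodes, a vertical line and a cell with two gates. Together they contribute $I_1$. In case (ii) of Theorem 3.1 we single out one more core, called *exceptional*. It has a top cell and a bottom cell, each with one gate and one node, joined by a line whose test is in $P$. Its contribution has entries $-\frac12\kappa ss'1_{x=x'}$. So it equals $-\kappa\Pi$, where $\Pi$ is a projection on $H$.

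**Lemma 4.2.** *Let $(\Sigma,P)$ be a connected core with $v\ge1$ nodes. In case (i), $\|V(\Sigma,P)\|\le\lambda^{-\sigma v/(8k)}$. In case (ii), $\|V(\Sigma,P)\|\le\lambda^{-11v}$ unless the core is exceptional.*

**Proof.** We may assume $V(\Sigma,P)\ne0$. Cutting along all the $U_j$ and $U_j'$ divides $\Sigma$ into *layers*: a central layer, upper layers $\Gamma_j$ with node sets $U_{j-1}\setminus U_j$, and lower layers. We call the cells of the layers *pieces*. A labelling obeys $P$ exactly when it passes the tests of each layer and gives equal labels to the two variables compared by each test in $P$.

We turn each layer into a system. If a test in $P$ has two distinct ends in one layer, it is a cell test, and we tie these ends. If its ends lie in different layers, we add the upper of the two variables to $R_2$ in its layer, and the lower one to $R_1$ in its layer.

Fix the signs and omit the factor (3.1). The matrix of the core is then the product of the matrices $A\otimes I$ of the layers. The identity factors carry the labels to be compared through the intermediate layers. Repeating a variable among the indices only adds zero rows or columns.

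A node of $\Gamma_j$ is *forced* if it belongs to a test in $P_j$. A piece of $\Gamma_j$ is *idle* if it contains a node of a cell test in $P_j$, but no end of a non-closed cell test in $P_j$. The same definitions apply to lower layers. The central layer has no forced nodes. A piece is *short* if $t=1$ and $d<\theta$. A node is *good* if its piece is neither short nor idle. We shall prove the following below.

**Sublemma 4.3.** *(i) In an upper layer, a short piece has its gate on top and contains an end of a line test in $P$. An idle piece has a single gate, at the bottom, and $k\le d\le2k-2$. Lower layers behave symmetrically, and the central layer has only good nodes.*

*(ii) A layer with $v'$ nodes, of which $g$ are good, has $\|A\|\le n^{\eta v'-c_0g/4}$.*

A cell of $\Sigma$ has at most two pieces with $t=1$, hence at most $4k-4$ nodes which are not good. Let $v_1$ be the number of nodes on cells having a good node. Then at least $v_1/(4k)$ nodes are good.

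Consider a cell with no good node. If it has no idle piece, then by (i) its nodes lie in a single short piece. So $t=1$ and $d\le k-1$, and its factor in (3.1) has modulus at most $\kappa^{1/2}$.

If it has an idle piece, take a cell test which makes that piece idle. Were this test not closed, both its ends would lie in the only other piece with nodes, which is short or idle. They would then be the ends of a test of that layer, and no labelling could obey $P$. So the test is closed, and the cell has $t=0$ and $k+1\le d\le2k-1$. Summing over its sign shows that $d$ is even. Its factor is therefore at most $\delta\lambda^{2k-2}=\kappa$. This situation cannot occur when $k=2$.

Summing over at most $2^v$ choices of signs, we obtain
$$\|V(\Sigma,P)\|\le(2n^\eta)^v\,\lambda^{v_1}\lambda^{-25v_1}\,\kappa^{(v-v_1)/(4k)}.$$
This proves case (i). In case (ii), a cell with no good node has just one node, and its line ends on another cell. If that cell has no good node either, the core is exceptional. Otherwise $v\le2v_1$, and the bound follows. ∎

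**Proof of Sublemma 4.3.** Consider an upper layer or the central layer. In $\Gamma_j$, a test of $P_j$ meeting the layer crosses its bottom and not its top. So forced nodes are joined to the bottom through forced nodes. The minimality of the cuts and Lemma 1.1(iii) give
$$h(U)\ge\ell^-\ \text{ for all }U,\qquad h(U)\ge\ell^+\ \text{ if }U\text{ has no forced node}.\tag{4.4}$$

(i) If a piece has a single gate, at the bottom, the first inequality applied to the complement of its nodes gives $d\ge\theta$. So a short piece has its gate on top. The second inequality, applied to its nodes, shows that one of them is forced. The piece has no bottom gate, so the test responsible is a line test. In particular the piece lies in $R_1\cap R_2$.

A test which makes a piece idle is either closed or has both ends below the layer. In both cases it runs along the whole boundary of the cell above the bottom of the layer. So the piece has no top gate and at most $2k-2$ nodes.

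(ii) The inequalities (4.4) say that the full set and the empty set solve two minimization problems, so they pass to unions of components. By (2.2) we may therefore discard stars. Take barriers from Proposition 2.1, and put $\chi(\rho)=d-\theta(2-t)$. Counting ends of lines and gates, we find
$$\Phi=\big(\ell^+-w(Z_1)\big)+\big(\ell^--w(Z_2)\big)-\sum_\rho\chi(\rho)+\sum_\rho e(\rho)\big(2-1_{Y_1}(\rho)-1_{Y_2}(\rho)\big).$$

First let $U$ be the set of nodes lying on no variable of $Y_2\setminus Z_2$. By the definition of a barrier, only variables of $Z_2$ have an edge in $\partial U$. Each short piece lies in $Z_2$. Adding all its nodes to $U$ removes it from the cut and adds at most $d$ lines. Hence (4.4) gives
$$\ell^--w(Z_2)\le\sum_{\rho\ \rm short}\chi(\rho).$$

Next let $U$ be the set of nodes lying on some variable of $Y_1\setminus Z_1$. Only variables of $Z_1$ have an edge in $\partial U$. A node forced by a line test is not in $U$, since its line and its piece both lie in $R_2$.

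Let $\rho$ be a piece with a forced node in $U$. It has a bottom gate, so it lies in $Y_2$ and not in $Y_1\setminus Z_1$. Being a neighbour of a line of $Y_1\setminus Z_1$, it lies in $Z_1$. Let $b$ be the number of its nodes in $U$. At most $4k$ of them are forced, since the tests concerned cross the gate. Removing these from $U$ adds at most $\min(b,4k)$ to the bound $w(Z_1)$ for $h(U)$. If $t=1$, we may instead remove all $b$ nodes, which adds at most $b-\theta$. Let ${\rm cost}(\rho)$ be the smaller available amount, and put ${\rm cost}=0$ for all other pieces. By (4.4), $\ell^+-w(Z_1)\le\sum{\rm cost}(\rho)$. Thus
$$\Phi\le-\sum_{\rho\ \rm not\ short}\Big[\chi(\rho)-{\rm cost}(\rho)-e(\rho)\big(2-1_{Y_1}(\rho)-1_{Y_2}(\rho)\big)\Big].$$

If $\rho$ has no forced node in $U$, the bracket is at least $d-(2-t)(\theta+e)\ge c_0d$, by (2.1). Otherwise the last term of the bracket vanishes. If $\rho$ is idle, its cost is at most $d-\theta$, so the bracket is non-negative. If it is not idle, it contains an end of a non-closed cell test in $P_j$. The line at this end is tied or lies in $R_2$, so $b\le d-1$. The bracket is then at least $\max(1,d-5k)\ge c_0d$. Hence $\Phi\le-c_0g$. ∎

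**Lemma 4.4.** *Let $\mathcal C=I_1+E$ be hermitian, with no blocks in degree 0, and assume $\|E_{l,l'}\|\le10^{-l-l'}$. Then the solution $Q$ of (4.3) is positive on $\mathcal F$.*

**Proof.** The form $X\cdot Y$ is the pull-back of $X\otimes Y$ under the map which sends a word to the sum of its splittings. Suppose that $Y\ge0$ has no blocks in degree 0, and that $X\ge0$ in degrees $\le m$. It follows that $X\cdot Y\ge0$ in degrees $\le m+1$.

We show by induction on $m$ that $Q\ge\frac12Q\cdot I_1\ge0$ in degrees $\le m$. This is clear for $m=0$. If it holds for $m$, then in degrees $\le m+1$ we have $Q\cdot I_1\ge0$, and for $l\ge2$
$$Q\cdot I_l=(Q\cdot I_1)\cdot I_{l-1}\le2\,Q\cdot I_{l-1}.$$
Since $E\ge-\sum_{l\ge1}10^{-l}I_l$, we obtain in those degrees
$$Q\ge Q\cdot I_1-\sum_{l\ge1}10^{-l}2^{l-1}\,Q\cdot I_1\ge\tfrac12\,Q\cdot I_1.\qquad∎$$

**Proof of Sublemma 3.2.** A connected core with $v\ge1$ nodes has at most $3v$ terminals and gates, and at most $2kv$ tests. So there are at most $C^v$ such cores. In case (i), Lemma 4.2 shows that Lemma 4.4 applies for large $n$.

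In case (ii), put $T=(I_1-\kappa\Pi)^{-1/2}$, so that $\|T\|\le\lambda$. Multiply $\mathcal C$ and $Q$ on both sides by $\bigoplus T^{\otimes l}$. This preserves (4.3), turns $I_1-\kappa\Pi$ into $I_1$, and leaves every other connected core with norm at most $\lambda^{-8v}$. So Lemma 4.4 applies again. In both cases $Q\ge0$, and (4.2) concludes the proof. ∎

## §5. Applications to Harmonic Analysis

**Proof of Theorem 0.1(ii).** We may assume $1/k+\varepsilon<1$. Put $n=\lceil N^{1/k+\varepsilon}\rceil$. Take an $N'\times N$ matrix $\Xi$ of independent signs, with $N'=C_1N$. If $C_1$ is a large integer, then with high probability
$$G=\Xi^*\Xi/N'-I\quad\text{satisfies}\quad\|G\|\le\tfrac12 .$$
Choose $\theta\in(k-1,k)$ so that $N'\le n^\theta$ for large $N$. The set $\mathcal G$ of $N'\times n$ sign matrices for which the conclusion of Theorem 3.1(i) holds has probability at least $\frac12$.

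In a product of $N'$ probability spaces, the Hamming distance to a set $\mathcal G$ is at least $s$ with probability at most $e^{-s^2/N'}/\mathbb P(\mathcal G)$ [T2, Prop. 2.1.1]. We apply this with the rows as coordinates and $s=N'/2$. There are only $e^{o(N)}$ sets of $n$ columns. So we can fix $\Xi$ with $\|G\|\le\frac12$ such that every set of $n$ columns agrees, on at least half the rows, with a member of $\mathcal G$.

To make the columns exactly orthogonal we use Krivine's device. The entrywise powers of $G$ have norms at most $2^{-j}$, so the matrix $(\sin(\pi G_{ij}/2))$ has norm at most $\sinh(\pi/4)<1$. Its diagonal is zero. Hence there is a Gaussian vector $(g_i)$ with covariance $I-(\sin(\pi G_{ij}/2))$, and the signs of its coordinates have Gram matrix $I-G$.

Let half of our probability space consist of the rows of $\Xi$, where $\varphi_i$ is the $i$-th column. On the other half let $\varphi_i={\rm sign}\,g_i$. The $\varphi_i$ are orthonormal. For any set $\Lambda$ of $n$ indices, Theorem 3.1(i) provides coefficients such that $S(a,p)\le C\sqrt n$ and
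$$\Big\|\sum_{i\in\Lambda}\varphi_i\otimes a_i\Big\|_p\ge4^{-1/p}n^{1/2+c}.$$
Since $K_p$ increases with $\Lambda$, the result follows. ∎

**Proof of Theorem 0.1(i).** We have $K_2\le1$. For $2\le p<\infty$ the norms $S(\cdot,p)$ form an interpolation scale, by [LP] and the boundedness of the Rademacher projection. So we may assume $p=2k$. We may also assume that $\varepsilon<1/k$ and that $N$ is large.

Let $d_i=\varphi_i\otimes a_i$, $f=\sum_\Lambda d_i$ and $S=S(a,p)\ge S(d,p)$. For $g:\{1,\dots,k\}\to\Lambda$ write $d_g=d_{g(1)}^*d_{g(2)}d_{g(3)}^*\cdots$, with $k$ factors. Thus $d_g=\psi_g\otimes a_g$, where $\psi_g$ and $a_g$ are the corresponding products. Pisier's Möbius inversion argument [P1, (4.1), (4.2) and Lemma 3.6] gives
$$\|f\|_p^k\le\Big\|\sum_{g\ \rm injective}d_g\Big\|_2+C_k\sum_{s<k}\|f\|_p^sS^{k-s},\qquad\sum_g\|a_g\|_2^2\le S^{2k}.$$
It therefore suffices to bound the operator $\Theta=\sum_{g\ \rm injective}\langle\cdot,\psi_g\rangle\psi_g$ on $L_2$.

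Select each index independently with probability $\pi_0=2N^{1/k-\varepsilon-1}$. Let $\Lambda_1,\dots,\Lambda_k$ be independent copies of $\Lambda$. Let $\Theta_r$ be the analogous operator for products of $r$ factors, with $g\in\Lambda_1\times\dots\times\Lambda_r$. Colour the indices at random with $k$ colours, and keep only those $g$ for which each $g(r)$ has colour $r$. Convexity and positivity then give $\mathbb E\|\Theta\|\le k^k\,\mathbb E\|\Theta_k\|$.

We use the matrix Chernoff bound [Tr]. If independent positive $D\times D$ matrices have norms at most $R$, and their sum has mean at most $\nu I$, then the sum has norm at least $tR$ with probability at most $D(e\nu/(tR))^t$.

Condition on $\Lambda_1,\dots,\Lambda_{r-1}$. Outside an event of probability $O(N^{-k})$, these sets have at most $2\pi_0N$ elements each. Then $\Theta_r$ is a sum of independent positive operators of norm at most $\|\Theta_{r-1}\|$, in dimension at most $N^k$. By Bessel's inequality its mean has norm at most $\pi_0(2\pi_0N)^{k-1}\le CN^{-k\varepsilon}$. Taking $t=3/\varepsilon$, we find by induction that $\|\Theta_k\|\le t^k$ with probability $1-O(N^{-k})$. As $\|\Theta_k\|\le N^k$ always, $\mathbb E\|\Theta\|$ is bounded. Hence some $\Lambda$ with $|\Lambda|\ge\pi_0N/2$ has $\|\Theta\|\le C$. ∎

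**Proof of Theorem 0.2.** Use (T) with $n=\lceil N^\alpha\rceil$ and $\theta=1/\alpha$. The set $\{\gamma_1,\dots,\gamma_n\}$ can be enlarged to a uniformly random set $\Lambda$ of $n$ elements. Take the $a_j$ from Theorem 3.1(i), and put
$$F(t)=\sum_je^{{\rm i}\phi_j}e^{2\pi{\rm i}\gamma_jt}a_j .$$
With high probability no frequency occurs more than $\log N$ times. The Fourier coefficients of $F$ then satisfy $S(\hat F,p)\le C\sqrt{n\log N}$. The real part of $F(x/N)$ is $\sqrt{n/2}\,f_x$. Writing $F$ as its convolution with a de la Vallée Poussin kernel, we obtain
$$C^p\int_0^1\|F(t)\|_p^p\,dt\ge\frac1N\sum_{x\le N}\|F(x/N)\|_p^p\ge\big(n^c\sqrt{n/2}\big)^p.\qquad∎$$

**Proof of Theorem 0.3.** Use Theorem 3.1(ii) with $\xi_{xi}=\varphi_i(x)$. Then $\|\sum\varphi_i\otimes a_i\|_q\le n^{1/2-c}$. On the other hand, the duality between rows and columns gives
$$n/4\le\sum\tau(a_i^2)\le S(a,\infty)\,|||a|||_1\le C\sqrt n\,|||a|||_q .\qquad∎$$

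**Remark.** Our coefficients are uniformly bounded. In Theorems 0.1(ii) and 0.2, inequality (0.1) therefore fails even when $S(a,p)$ is replaced by the larger quantity $(\sum\|a_i\|_\infty^2)^{1/2}$.
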